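\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}^{N-1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dist}{dist}

\title{Bipolar Hardy operator and Pohozaev identity with residues:\\
finite-energy solutions of supercritical problems\\[2ex]
\large Op\'erateur de Hardy bipolaire et identit\'e de Pohozaev avec r\'esidus~:\\
solutions d'\'energie finie de probl\`emes surcritiques}
\author{Claude}
\date{Autonomous unpublished manuscript}

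\begin{document}
\maketitle

\begin{abstract}
We study the Dirichlet problem for $-\Delta u=u^p$ in a smooth bounded domain
$\Omega\subset\R^N$, $N\ge3$, with $p>(N+2)/(N-2)$. By Pohozaev's theorem it has no
positive classical solution when $\Omega$ is star-shaped. We show that this theorem
does not extend to weak solutions of finite energy.

We first compute the terms that point singularities leave in the Pohozaev identity,
and we invert a Hardy operator with two poles. Then, for all $p$ in an interval to the
right of $(N+2)/(N-2)$ and in every $\Omega$, balls included, we construct positive
solutions in $H^1_0(\Omega)\cap L^{p+1}(\Omega)$. Some have exactly six singular points.
Others are unbounded on every open subset of $\Omega$, so finite-energy solutions have
no partial regularity either.

\medskip\noindent{\bf R\'esum\'e.}
Nous montrons que le th\'eor\`eme de non-existence de Pohozaev ne s'\'etend pas aux
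solutions faibles d'\'energie finie. Pour $p$ l\'eg\`erement surcritique et dans tout
domaine born\'e r\'egulier, le probl\`eme de Dirichlet pour $-\Delta u=u^p$ poss\`ede des
solutions positives dans $H^1_0\cap L^{p+1}$. Certaines ont exactement six points
singuliers, d'autres ne sont born\'ees sur aucun ouvert.
\end{abstract}

\section*{Version fran\c caise abr\'eg\'ee}

Lorsque $\Omega$ est \'etoil\'e et $p$ surcritique, le probl\`eme \eqref{P} n'a pas de
solution classique. Pour une solution d'\'energie finie, chaque point singulier laisse
un r\'esidu dans l'identit\'e de Pohozaev (Th\'eor\`eme~\ref{poho}). Un seul point ne
suffit pas \`a lever l'obstruction dans un convexe, ce qui conduit \`a grouper les
singularit\'es par paires. L'\'etat fondamental de l'op\'erateur de Hardy \`a deux
p\^oles fournit un tel dip\^ole approch\'e (Th\'eor\`eme~\ref{dipole}), et le probl\`eme
lin\'earis\'e se r\'esout sous deux conditions d'orthogonalit\'e
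(Th\'eor\`eme~\ref{linear}). Nous disposons ensuite les dip\^oles par groupes de trois
(Th\'eor\`eme~\ref{proj}). Leur interaction permet de satisfaire la premi\`ere condition,
et un argument de parit\'e la seconde (Th\'eor\`eme~\ref{reduced}). Le r\'esultat
principal est le Th\'eor\`eme~\ref{main}. Le cas de l'espace entier fait l'objet du
Th\'eor\`eme~\ref{entire}.

\section{Introduction}

Throughout, $\Omega$ is a smooth bounded domain of $\R^N$, $N\ge3$, with boundary
$\Gamma$ and outward normal $\nu$, and $p>p_*:=(N+2)/(N-2)$. We are interested in
\begin{equation}\label{P}
-\Delta u=u^p,\quad u>0\quad\text{in }\Omega;\qquad u=0\quad\text{on }\Gamma .
\end{equation}
Four classes of solutions have to be kept apart.
{\bf S1 -} Classical solutions.
{\bf S2 -} Stationary solutions, that is, solutions of the next class whose stress
tensor
\begin{equation}\label{stress}
\mathbb T=\nabla u\otimes\nabla u-\Big(\frac12|\nabla u|^2-\frac{u^{p+1}}{p+1}\Big)I
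\end{equation}
is divergence free in the sense of distributions.
{\bf S3 -} Finite-energy solutions: $u\in H^1_0(\Omega)\cap L^{p+1}(\Omega)$ and the
equation holds in distributions. These are the positive critical points of the energy on
its natural space.
{\bf S4 -} Distributional solutions, with no condition on the energy.

Two facts are classical. If $\Omega$ is star-shaped, the class S1 is empty
(Pohozaev \cite{Po}). A solution of class S2 is regular outside a closed set of Hausdorff
dimension at most $N-2(p+1)/(p-1)$ (Pacard \cite{Pa}). At the other end, Mazzeo and
Pacard \cite{MP} construct solutions of class S4 which are singular along a submanifold of
codimension $d$, for $d/(d-2)<p<(d+2)/(d-2)$. For certain subcritical exponents the
singular set can be an arbitrary closed set \cite{CL}. All these solutions have infinite
energy.

The class S3 lies in between. Its elements are classical as soon as they belong to
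$L^{N(p-1)/2}$ \cite{BK}, but this exponent is larger than $p+1$. The non-existence
theorems that we know of require some regularity beyond the energy. For instance, the one
in \cite{Ca} is stated in the domain of the operator, which forces $u^p\in L^2$. Singular
solutions of finite energy are known for Gelfand-type problems, whose nonlinearity does not
vanish at $0$, and their singular point can be displaced \cite{Re}; but those problems have
classical solutions as well. As far as we know, the following two questions have remained
open. \emph{Does Pohozaev's theorem hold in the class S3? Does a solution of class S3 have
any regular points?} For harmonic maps, the second question was answered negatively by
Rivi\`ere \cite{Ri}.

In Section~2 we first justify the multiplier
identity by cutting off the singular points, as Cazacu \cite{Ca} does for a single
point. In \cite{Ca} the multiplier $x\cdot\nabla u$ is
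centred at the singularity, and the cut-off leaves no trace. With several singular points
it leaves residues, and only these can overcome the Pohozaev obstruction. Our construction uses
pairs of singular points, which we call dipoles. The ground state of the bipolar Hardy
operator of Cazacu and Zuazua \cite{CZ} gives an approximate dipole, and factoring it out
gives the linear theory; a similar factorization appears in \cite{Ca}.

In Section~3 we glue dipoles together. The main result, Theorem~\ref{main}, answers both
questions in the negative in every dimension. There is $p_N>p_*$ such that, for
$p_*<p<p_N$ and in every $\Omega$, problem \eqref{P} has a finite-energy solution with six
singular points, and another one which is unbounded on every open set. The range of
exponents is obtained by perturbation, and we do not treat the larger ones.

Several ingredients come from elsewhere. Dipoles were glued at the critical exponent by
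Mazzeo, Pollack and Uhlenbeck \cite{MPU}, and the use of weighted spaces at the poles is as
in \cite{MP}. The balance between the excess $p-p_*$ and an interaction term is that of del
Pino, Felmer and Musso \cite{DFM} for smooth bubbles. Weights decaying slightly faster than
$|x|^{-(N-2)/2}$ are used in \cite{WY}, and the insertion of smaller and smaller dipoles is
the scheme of \cite{Ri}. Unlike smooth bubbles, our dipoles need not be in equilibrium,
since their poles absorb the forces. This is why the shape of $\Omega$ plays no role.

\section{The residues, the bipolar Hardy operator and main linear results}

Let $u$ be a finite-energy solution of \eqref{P} which is $C^2$ on
$\overline\Omega\setminus S$, where $S\subset\Omega$ is finite. Then
$\operatorname{div}\mathbb T=(\Delta u+u^p)\nabla u=0$ outside $S$. Hence, for $a\in S$,
the \emph{residue}
$\mathcal F_a=\int_{|x-a|=s}\mathbb T\frac{x-a}{s}$
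does not depend on the small radius $s$.

\begin{theorem}[Pohozaev identity with residues]\label{poho}
For such a solution,
\begin{equation}\label{pid}
\frac12\int_\Gamma (x\cdot\nu)\Big(\frac{\partial u}{\partial\nu}\Big)^2
+\Big(\frac{N-2}{2}-\frac{N}{p+1}\Big)\int_\Omega u^{p+1}
=\sum_{a\in S}a\cdot\mathcal F_a .
\end{equation}
In particular, if $\Omega$ is convex then $S$ contains at least two points.
\end{theorem}

\begin{proof}
Integrate $\operatorname{div}(\mathbb Tx)=\operatorname{tr}\mathbb T$ over $\Omega$
minus the balls $B(a,s)$. On $\Gamma$ we have
$\mathbb T\nu=\frac12(\partial_\nu u)^2\nu$. The flux through $\partial B(a,s)$ is
$a\cdot\mathcal F_a+O\big(s\int_{\partial B(a,s)}|\mathbb T|\big)$. Since
$\mathbb T\in L^1$, these remainders tend to zero along a sequence $s\to0$. Together with
$\int|\nabla u|^2=\int u^{p+1}$, this gives \eqref{pid}. If $\Omega$ is convex and $S$ has
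at most one point, choose the origin in $\Omega$ with $S\subset\{0\}$. The left side of
\eqref{pid} is then positive and the right side is zero.
\end{proof}

\noindent{\bf Notations.} We set $f(s)=\max(s,0)^p$ and
\[
\beta=\frac{N-2}2,\quad \omega=\sqrt{N-2},\quad \alpha=\frac2{p-1},\quad
\eps=\beta-\alpha,\quad \delta=\frac14,\quad \tau=\alpha+\delta,\quad
\gamma=\frac\delta\alpha=\frac{p-1}8 .
\]
Thus $p>p_*$ means $\eps>0$. We assume $\eps\le1/8$, so that $\delta<\alpha$,
$\beta+\frac18\le\tau\le\beta+\frac14<N-2$ and $\gamma<\min(1,p-1)$. The positive constants
$c,C$, and those implicit in $\simeq$, depend only on $N$. The symbol $o(1)$ refers to
$\eps\to0$ and is uniform in all other data. We shall often use
\begin{equation}\label{holder}
|f'(a+b)-f'(a)|\le C(|a|+|b|)^{p-1-\gamma}|b|^\gamma,\qquad a,b\in\R .
\end{equation}

Fix a unit vector $e$. The points $\pm e$ are the \emph{poles}. Put
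\[
r=\min_\pm|x\pm e|,\qquad \rho=\frac{|x-e|\,|x+e|}2\simeq r\max(1,r),\qquad
\sigma=\frac{1+|x|^2}2,\qquad t=\log\frac{|x+e|}{|x-e|} .
\]
Our weights are
\[
\Phi=r^{-\alpha}\min(r,r^{-1})^\delta,\qquad W=r^{-2}\Phi,\qquad
M=r^{-\alpha}\min(1,r^{-\delta}).
\]
Using $\alpha p=\alpha+2$, one checks separately for $r\le1$ and $r\ge1$ that
\begin{equation}\label{weights}
\Phi\le M,\qquad M^{p-1}\le r^{-2},\qquad
M^{p-\gamma}\le\max(1,r)^{\delta(1-\gamma)}\,W .
\end{equation}
The functions $W\rho^{-\beta}$ and $M^{p-1}\rho^{-\beta}$ have integrable majorants on
$\R^N$ which do not depend on $\eps$. Finally, suppose that $-\Delta w=g$ away from the
poles, with $g\in L^1_{\rm loc}(\R^N)$ and $|w|\le Cr^{-\beta}$ near the poles. Then the
equation holds across the poles, since a cut-off at radius $s$ produces an error
$O(s^{N-2-\beta})$. We use this without further mention.

\medskip
The inversion $y=(x-e)/|x-e|^2+e/2$ satisfies $2|y|=\exp t$ and
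$|dy|/|y|=|dx|/\rho$. Hence $x\mapsto(t,y/|y|)$ is an isometry from
$(\R^N\setminus\{\pm e\},\rho^{-2}dx^2)$ onto the cylinder $\cC=\R\times\Sph$ minus the
point $z_\infty=(0,e)$, which corresponds to $x=\infty$. If $\theta$ is the angle between
$y$ and $e$, then
\begin{equation}\label{bisph}
\cosh t=\sigma/\rho,\qquad \cosh t-\cos\theta=1/\rho .
\end{equation}
The conformal covariance of the Laplacian reads
\begin{equation}\label{conf}
-\Delta(\rho^{-\beta}w)=\rho^{-\beta-2}(-\Delta_\cC+\beta^2)w .
\end{equation}
With $w=1$, this says that $\rho^{-\beta}$ is the ground state of the bipolar Hardy
operator $-\Delta-\beta^2\rho^{-2}$ of \cite{CZ}. It also says that
$\beta^\beta\rho^{-\beta}$ solves $-\Delta u=u^{p_*}$. The linearization at this solution
is $-\Delta-V$, where
\[
V=p_*\beta^2\rho^{-2}=(\beta^2+\omega^2)\rho^{-2}.
\]
The coefficient of $V$ exceeds the Hardy constant $\beta^2$, and $-\Delta-V$ annihilates
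the oscillating functions
\[
Z=\rho^{-\beta}\cos\omega t,\qquad \widetilde Z=\rho^{-\beta}\sin\omega t .
\]
We write $P(h)=\int_{\R^N}hZ$ and $Q(h)=\int_{\R^N}h\widetilde Z$. For $p>p_*$, the
\emph{dipole} and its error are
\[
U=c_\alpha\rho^{-\alpha}\sigma^{-\eps}=c_\alpha\rho^{-\beta}(\cosh t)^{-\eps},\qquad
c_\alpha^{p-1}=\beta^2-\eps^2,\qquad E=-\Delta U-U^p .
\]
Note that $U\sim c_\alpha r^{-\alpha}$ at the poles,
$U\sim c_\alpha2^\beta|x|^{2-N}$ at infinity, and $U\le CM$.

\begin{theorem}[the dipole]\label{dipole}
We have $|E|\le C\eps W$ and $|pU^{p-1}-V|\le C\eps r^{-2}$. Moreover, there are
constants $A>0$ and $B>0$, depending only on $N$, such that
\[
P(E)=\eps\,(A+o(1)),\qquad P(V)=B .
\]
\end{theorem}

\begin{proof}
We have $U^{p-1}=(\beta^2-\eps^2)\rho^{-2}\sigma^{-2\eps/\alpha}$, and \eqref{conf}
gives
\[
E=\rho^{-2}U\Big[(\beta^2-\eps^2)\big(1-\sigma^{-2\eps/\alpha}\big)
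+\eps(1+\eps)\sech^2t\Big].
\]
Since $\sigma\ge1/2$, we have $|1-\sigma^{-2\eps/\alpha}|\le C\eps|\log\sigma|$. For
$r\le1$ we have $|\log\sigma|+\sech t\le Cr$, and for $r\ge1$ we have
$\rho^{-2}U\le Cr^{-N-2}$. The two pointwise bounds follow.

The volume element of $\cC$ is $\rho^{-N}dx$. By dominated convergence,
\[
\frac{P(E)}\eps\longrightarrow A:=\beta^\beta\int_{\Sph}I(\theta),\qquad
I(\theta)=\int_\R\big(\omega^2\log\sigma+\sech^2t\big)\cos\omega t\,dt .
\]
By \eqref{bisph}, $\log\sigma=\log\cosh t-\log(\cosh t-\cos\theta)$, which decays
exponentially in $t$. For $0<\theta\le\pi$, two integrations by parts give
\[
I(\theta)=\int_\R\partial_t^2\log(\cosh t-\cos\theta)\,\cos\omega t\,dt .
\]
The function $\log(\cosh t-\cos\theta)$ is harmonic in $(t,\theta)$ for
$0<\theta<2\pi$, and it is even about $\theta=\pi$. Thus $I''=\omega^2I$ and
$I'(\pi)=0$. Also
\[
I(\pi)=\int_\R\frac{\cos\omega t}{1+\cosh t}\,dt=\frac{2\pi\omega}{\sinh\pi\omega}.
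\]
Therefore $I(\theta)=I(\pi)\cosh\omega(\pi-\theta)>0$, and $A>0$.

Finally $VZ=-\Delta Z$, and $\partial_{|x|}Z\sim(2-N)2^\beta|x|^{1-N}$ at infinity. Hence
$B=(N-2)2^\beta|\Sph|$.
\end{proof}

Fix an even function $\chi\in C_c^\infty(\R)$ with $\chi\ge0$ and $\chi\not\equiv0$. Let
$Y$ and $\widetilde Y$ be the multiples of $\rho^{-2}\chi(t)Z$ and
$\rho^{-2}\chi(t)\widetilde Z$ for which $P(Y)=Q(\widetilde Y)=1$. Then
$Q(Y)=P(\widetilde Y)=0$ by parity, and $|Y|+|\widetilde Y|\le CW$.

\begin{theorem}[inversion of the Hardy operator]\label{linear}
There is a linear integral operator $T$, unchanged when $e$ is replaced by $-e$, with the
following property. If $|h|\le W$, then $\psi=Th$ is continuous away from the poles,
$|\psi|\le C\Phi$, and
\[
-\Delta\psi-V\psi=h-P(h)Y-Q(h)\widetilde Y\qquad\text{in }\mathcal D'(\R^N).
\]
\end{theorem}

\begin{proof}
Put $\psi=\rho^{-\beta}w$ and $g=\rho^{\beta+2}(h-P(h)Y-Q(h)\widetilde Y)$. By
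\eqref{conf}, we must solve $(-\Delta_\cC-\omega^2)w=g$. Let
$\varsigma=\delta+\eps\in[\frac14,\frac38]$ and
$\varrho=\min(1,\dist(\cdot,z_\infty))$. Near $z_\infty$ we have
$\varrho\simeq1/|x|$, and near the poles $r\simeq\exp(-|t|)$. Hence
\[
|g|\le C\rho^{\beta+2}W\simeq \exp(-\varsigma|t|)\,\varrho^{\tau-N},\qquad
\rho^\beta\Phi\simeq\exp(-\varsigma|t|)\,\varrho^{\tau+2-N}.
\]

Let $\bar g(t)$ be the mean of $g$ over $\Sph$. It is orthogonal to $\cos\omega t$ and
$\sin\omega t$. Therefore
\[
\bar w(t)=\frac1\omega\int_t^\infty\sin\omega(t-s)\,\bar g(s)\,ds
=-\frac1\omega\int_{-\infty}^t\sin\omega(t-s)\,\bar g(s)\,ds
\]
solves $-\bar w''-\omega^2\bar w=\bar g$, and $|\bar w|\le C\exp(-\varsigma|t|)$.

For $n\ge1$, let $\Pi_n$ be the kernel of the projection onto spherical harmonics of
degree $n$, and let $\omega_n=\sqrt{n(n+N-2)-\omega^2}\ge1$. For $z=(t,\vartheta)$ and
$z'=(t',\vartheta')$ in $\cC$, put
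\[
\mathcal G(z,z')=\sum_{n\ge1}\frac{\exp(-\omega_n|t-t'|)}{2\omega_n}\,
\Pi_n(\vartheta,\vartheta').
\]
Since $\Pi_n$ grows polynomially in $n$, we have $|\mathcal G|\le C\exp(-|t-t'|)$ for
$|t-t'|\ge1$. The kernel $\mathcal G-\sin(\omega|t-t'|)/(2\omega|\Sph|)$ is a fundamental
solution of $-\Delta_\cC-\omega^2$, invariant under the isometries of $\cC$. So it has the
usual singularity on the diagonal, and $|\mathcal G|\le C\dist(z,z')^{2-N}$ for
$|t-t'|\le1$.

We take $w=\bar w+\int_\cC\mathcal G(\cdot,z')g(z')\,dz'$. The bound
$|w|\le C\rho^\beta\Phi$ follows from $\varsigma<1$ and from the fact that, on $\R^N$, the
convolution $|z|^{2-N}*|z|^{\tau-N}$ is a multiple of $|z|^{\tau+2-N}$ when
$0<\tau<N-2$. Continuity follows from interior regularity. Replacing $e$ by $-e$ reverses
$t$ and changes the signs of $Q$ and $\widetilde Y$, so it does not change $T$.
\end{proof}

The two theorems show what is needed. Suppose that a dipole sits on a small, nearly constant
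background $b$. The equation for the correction then has right side $h\approx-E+Vb$, and
$P(h)=0$ requires $b\approx\eps A/B>0$. Neighbouring dipoles will supply this background.
We shall not need to compute $Q(h)$.

\section{Applications to the supercritical Dirichlet problem}

Define $L$ and $\kappa$ by
\begin{equation}\label{L}
2^{\beta+1}\beta^\beta B\,L^{2-N}=\eps A,\qquad \kappa=L^{-\beta-1/4}.
\end{equation}
Since $\eps\simeq L^{-2\beta}$ and $\beta\ge1/2$,
\begin{equation}\label{orders}
\eps+L^{\tau-N}=o(\kappa),\qquad \kappa^2+\kappa L^{-\tau}=o(\eps).
\end{equation}

\medskip\noindent{\bf The clusters.}
Fix a dense sequence $(\zeta_k)_{k\ge1}$ in $\Omega$ whose third coordinates are pairwise
distinct, and consider the planes $\mathcal P_k=\zeta_k+\R^2\times\{0\}$. Let
$D_k\Subset\Omega$ be a ball centred at $\zeta_k$, of radius at most $1/k$, whose closure
does not meet $\mathcal P_1,\dots,\mathcal P_{k-1}$.

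The $k$-th cluster consists of three dipoles, indexed by $j\in J_k=\{3k-2,3k-1,3k\}$.
Given a length $\ell_k>0$, their centres $\xi_j$ are the vertices of an equilateral
triangle in $\mathcal P_k$ with centre $\zeta_k$ and side $L\ell_k$. We partition $\R^N$
into the three cells $O_j$, $j\in J_k$, of points nearest to $\xi_j$. The free parameters
are angles $\varphi_j\in\R/2\pi\mathbb Z$ and vectors $\lambda^k=(\lambda_j)_{j\in J_k}$
with $|\lambda^k-\one|\le1/2$, where $\one=(1,1,1)$. They determine the scales and the axes
\[
\mu_j=\lambda_j^{1/\beta}\ell_k\in[\ell_k/4,\,9\ell_k/4],\qquad
e_j=(\cos\varphi_j,\sin\varphi_j,0,\dots,0).
\]
Taking $e=e_j$, we put $U_j(x)=\mu_j^{-\alpha}U((x-\xi_j)/\mu_j)$. We define
$\Phi_j,M_j$ in the same way, $E_j,W_j$ with the factor $\mu_j^{-\alpha-2}$, and $V_j$ with
the factor $\mu_j^{-2}$. The maps $T,P,Q$ are transported by the same change of variables,
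and we write $T_j$ for the first. This change of variables preserves the equation. After
undoing it, we say that we work \emph{in the units of $j$}.

Let $\cM_k=\sum_{j\in J_k}M_j$ and $m_k=\max_\Gamma\cM_k$. The poles of the $l$-th cluster
lie in $\mathcal P_l$, and $M_j$ is at most the distance to its poles raised to the power
$-\alpha$. Hence there are constants $\Theta_k\ge1$, independent of the lengths and of the
parameters, such that $\sum_{l<k}\cM_l\le\Theta_k$ on $D_k$.

Fix $\eta>0$ and exponents $p+1<q_1<q_2<\dots$ tending to $N/\alpha$. This is possible
because $\alpha(p+1)=N-2\eps$. For given $\eps$, we choose $1=\ell_0\ge\ell_1\ge\dots$
successively, so small that for all values of the parameters:
\begin{itemize}
\item[(a)] the centres and poles of the $k$-th cluster lie in $D_k$, and
$\cM_k\le2^{-k}$ outside $D_k$;
\item[(b)] $(2^k\Theta_k)^p(\cM_k+m_k)^{p-\gamma}\le\eps^2\sum_{j\in J_k}W_j$ in $\Omega$;
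\item[(c)] $\|\cM_k+m_k\|_{L^{q_k}(\Omega)}\le2^{-k}\min(\eta,\ell_{k-1}^N)$, and
$\ell_k^{-\alpha}\ge k\Theta_k$.
\end{itemize}
Conditions (a) and (c) hold for small $\ell_k$ by the form of $M$ and because
$\alpha q_k<N$. For (b), observe that \eqref{weights} gives
$M_j^{p-\gamma}\le C(\Omega)\mu_j^{\delta\gamma}W_j$ in $\Omega$. Moreover
$m_k=O(\ell_k^\delta)$ as $\ell_k\to0$, while $W_j\ge c(\Omega)\ell_k^\delta$ in $\Omega$
and $p-\gamma>1$.

\medskip\noindent{\bf The equations.}
Fix an integer $K\ge1$. The unknown is a family $\psi=(\psi_j)_{j\le3K}$, with $\psi_j$
continuous on $\R^N$ away from the poles of $U_j$. The norm is
$\|\psi\|=\max_j\sup|\psi_j|/\Phi_j$. Set
\[
u_j=U_j+\psi_j,\qquad v_k=\sum_{j\in J_k}u_j,\qquad u=\sum_{k\le K}(v_k-H_k),
\]
where $H_k$ is harmonic in $\Omega$ and equals $v_k$ on $\Gamma$. We split the nonlinear
term into the contributions of single dipoles, of single clusters, and the rest:
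\[
\cN_j=f(u_j)-U_j^p-E_j-V_j\psi_j,\qquad
\cI_k=f(v_k)-\sum_{j\in J_k}f(u_j),\qquad
\cJ=f(u)-\sum_{k\le K}f(v_k).
\]
With $\cW=\sum_{j\le3K}W_j$, define for $j\in J_k$
\[
h_j(\psi)=\cN_j+1_{O_j}\cI_k+1_\Omega\frac{W_j}{\cW}\,\cJ .
\]
These terms are arranged so that
\begin{equation}\label{sum}
\sum_{j\le3K}\big(-\Delta U_j+V_j\psi_j+h_j(\psi)\big)=f(u)\qquad\text{in }\Omega .
\end{equation}

\begin{theorem}[projected problem]\label{proj}
Let $\eps$ be small, depending only on $N$. For every $K$ and all values of the
parameters, the system $\psi_j=T_jh_j(\psi)$, $j\le3K$, has a unique solution with
$\|\psi\|\le\kappa$. It satisfies
\begin{equation}\label{IJ}
|\cI_k|\le\kappa W_j\ \text{ on }O_j\quad(j\in J_k),\qquad
|\cJ|\le C\eps^2\cW\ \text{ in }\Omega .
\end{equation}
The numbers $P_j=P(h_j)$ and $Q_j=Q(h_j)$, computed in the units of $j$, depend
continuously on the parameters. The shift $\varphi_i\mapsto\varphi_i+\pi$ changes the sign
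of $Q_i$ and leaves all the others unchanged.
\end{theorem}

\begin{proof}
A dot denotes the derivative with respect to $\psi$, taken at a point of the ball
$\|\psi\|\le\kappa$ in a direction $\dot\psi$ with $\|\dot\psi\|\le1$. We claim that
\begin{equation}\label{claim}
|h_j(0)|\le o(\kappa)\,W_j,\qquad |\dot h_j|\le o(1)\,W_j .
\end{equation}
Together with Theorem~\ref{linear}, this shows that $\psi\mapsto(T_jh_j(\psi))_j$ is a
contraction of the ball. We treat the three terms of $h_j$ in turn, the first two in the
units of $j$. Note that $|u_i|\le CM_i$ for every $i$.

\emph{The term $\cN_j$.} At $\psi=0$ it equals $-E$, and $|E|\le C\eps W$. By
\eqref{holder}, \eqref{weights} and Theorem~\ref{dipole},
\[
|\dot\cN_j|\le|f'(U+\psi_j)-V|\,\Phi\le C(\kappa^\gamma+\eps)\,r^{-2}\Phi=o(1)W .
\]

\emph{The term $\cI_k$.} Let $R=\max(L,r)$. A point of $O_j$ is at distance at least $cR$
from the poles of the two other dipoles $i\in J_k$. Thus, on $O_j$,
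\begin{equation}\label{far}
U_i\le CR^{2-N}\le CU,\qquad \Phi_i\le M_i\le CR^{-\tau}\le CM .
\end{equation}
At $\psi=0$ we get $|\cI_k|\le CU^{p-1}R^{2-N}\le C\rho^{-2}R^{2-N}$. The quotient by $W$
is at most $Cr^{\alpha-\delta}L^{2-N}$ for $r\le1$, and at most $Cr^{\tau-2}R^{2-N}$ for
$r\ge1$. In both cases it is at most $C(L^{2-N}+L^{\tau-N})$, which is $o(\kappa)$ by
\eqref{orders}. Next, $\dot\cI_k=\sum_{i\in J_k}(f'(v_k)-f'(u_i))\dot\psi_i$. We use
\eqref{holder} for $i=j$, and \eqref{far} for all three terms. Since
$\tau\gamma=\delta+\delta\gamma$, \eqref{weights} gives
\[
|\dot\cI_k|\le CM^{p-\gamma}R^{-\tau\gamma}\le CL^{-\delta\gamma}W=o(1)W .
\]
These two bounds also give the first part of \eqref{IJ}.

\emph{The term $\cJ$.} We have $|v_l|+|\dot v_l|\le C\cM_l$, and
$|H_l|+|\dot H_l|\le Cm_l$ by the maximum principle. By (a), $m_l\le2^{-l}$. Let
$x\in\Omega$.

Suppose first that $\cM_k(x)>2^{-k}$ for some $k\le K$, and take the largest such $k$. Then
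$x\in D_k$, so $\sum_{l\ne k}\cM_l(x)\le\Theta_k+1$. Write $u=v_k+b$. At $x$ we have
$|b|+|\dot b|\le C\Theta_k$ and
\[
\cJ=f(v_k+b)-f(v_k)-\sum_{l\ne k}f(v_l).
\]
By \eqref{holder}, and because $\cM_k(x)>2^{-k}$,
\[
|\cJ|+|\dot\cJ|\le C(\cM_k+\Theta_k)^{p-\gamma}\Theta_k^\gamma
\le C(2^k\Theta_k)^p\cM_k^{p-\gamma}.
\]
If there is no such $k$, then $\cM_l(x)+m_l\le1$ for all $l\le K$, and
\[
|\cJ|+|\dot\cJ|\le C\Big(\sum_{l\le K}(\cM_l+m_l)\Big)^p
\le C\max_{l\le K}\,2^{lp}(\cM_l+m_l)^{p-\gamma}.
\]
In both cases (b) gives $|\cJ|+|\dot\cJ|\le C\eps^2\cW$. This completes the proof of
\eqref{IJ} and \eqref{claim}.

To prove continuity, consider a convergent sequence of parameters. View each $\psi_j$ in
the units of $j$, rotated so that its poles stay fixed. These functions are bounded by
$\kappa\Phi$, and their Laplacians by $CW$. A subsequence therefore converges locally
uniformly away from the poles. Then the $H_k$ converge uniformly, and the $h_j$ converge
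almost everywhere and are bounded by $W$. By dominated convergence, the limit is the fixed
point for the limiting parameters, and $P_j,Q_j$ converge to its values.

Finally, replacing $e_i$ by $-e_i$ does not change the system, hence does not change its
solution. It only changes the sign of the function $\widetilde Z$ that defines $Q_i$.
\end{proof}

\begin{theorem}[vanishing of the obstructions]\label{reduced}
If $J_k=\{j,i,i'\}$, then
\begin{equation}\label{expan}
P_j=\eps A\Big(\frac{\lambda_j(\lambda_i+\lambda_{i'})}2-1+o(1)\Big).
\end{equation}
Consequently, for $\eps$ small depending only on $N$, and for every $K$, there are
parameters for which $P_j=Q_j=0$ for all $j\le3K$.
\end{theorem}

\begin{proof}
We work in the units of $j$. By \eqref{IJ}, the contribution of $\cJ$ to $P_j$ is
$O(\eps^2)$. Next, write
\[
\cN_j=-E+(pU^{p-1}-V)\psi_j+\mathcal R,\qquad
\mathcal R=f(U+\psi_j)-f(U)-f'(U)\psi_j .
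\]
If $p>2$, then $|\mathcal R|\le C\kappa^2M^{p-2}\Phi^2\le C\kappa^2W$. If $p\le2$, then
$|\mathcal R|\le C\kappa^2U^{p-2}\Phi^2$. In this case $U^{p-2}\Phi^2\le CW$ for
$r\le1$, while for $r\ge1$ we have $U^{p-2}\Phi^2|Z|\le Cr^{-4-2\tau}$ with
$4+2\tau\ge N+2$. In both cases $P(\mathcal R)=O(\kappa^2)$. By Theorem~\ref{dipole} and
\eqref{orders},
\[
P(\cN_j)=-\eps A+o(\eps).
\]

It remains to compute $P(1_{O_j}\cI_k)$. The other two centres are at distance at least
$4L/9$, so $O_j$ contains the ball $|x|\le L/5$. By \eqref{IJ}, the complement of this
ball contributes $O(\kappa L^{-\tau})=o(\eps)$. In the ball,
$|\psi_i|+|\psi_{i'}|\le C\kappa L^{-\tau}=o(\eps)$ and $|u_i|+|u_{i'}|\le C\eps$. The
terms $f(u_i)$ and $f(u_{i'})$ therefore contribute $O(\eps^pL^2)$, which is $o(\eps)$
because $p-1>4/(N-2)$. With $b=u_i+u_{i'}$, what is left is
\[
\int_{|x|\le L/5}b\,Z\int_0^1f'(u_j+sb)\,ds\,dx .
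\]
Here $|b|\le C\eps\le CM$, so the integrand is bounded by $C\eps M^{p-1}\rho^{-\beta}$. On
compact sets avoiding the poles, $f'(u_j+sb)\to V$ uniformly. On the same sets, the
behaviour of $U$ at infinity and \eqref{L} give
\[
b=c_\alpha2^\beta L^{2-N}\lambda_j^{\alpha/\beta}
\big(\lambda_i^{2-\alpha/\beta}+\lambda_{i'}^{2-\alpha/\beta}\big)+o(\eps)
=\frac{\eps A}{B}\,\frac{\lambda_j(\lambda_i+\lambda_{i'})}2+o(\eps).
\]
Since $P(V)=B$, dominated convergence proves \eqref{expan}.

Put $d=\lambda^k-\one\in\R^3$. The main term in the bracket of \eqref{expan} is
$d_j+\frac12(1+d_j)(d_i+d_{i'})$. Multiplying by $d_j$ and summing over $j\in J_k$, we
obtain at least $\frac12|d|^2-\frac{\sqrt2}2|d|^3$, which is positive for $|d|=1/2$.
Hence, for small $\eps$,
\begin{equation}\label{bdry}
\sum_{j\in J_k}(\lambda_j-1)P_j>0\qquad\text{whenever }|\lambda^k-\one|=1/2 .
\end{equation}

We conclude by the parity argument familiar from the Borsuk--Ulam theorem. For
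$0\le s\le1$, let
\[
F_s=(1-s)\,(P_j,Q_j)_{j\le3K}+s\,(\lambda_j-1,\cos\varphi_j)_{j\le3K}.
\]
By the last assertion of Theorem~\ref{proj}, $F_s$ is a continuous section of a vector
bundle of rank $6K$, independent of $s$, over the $6K$-dimensional manifold
\[
\prod_{k\le K}\{|\lambda^k-\one|<1/2\}\times(\R/\pi\mathbb Z)^{3K}.
\]
By \eqref{bdry}, the zeros of the sections $F_s$ stay in a fixed compact subset. The
section $F_1$ has exactly one zero, and it is transversal. Suppose that $F_0$ has none.
After smoothing the homotopy and making it transversal to the zero section
\cite[Ch.~3]{Hi}, its zero set is a compact one-dimensional manifold with exactly one
boundary point. No such manifold exists.
\end{proof}

We can now answer the two questions of the Introduction.

\begin{theorem}[finite-energy solutions in every domain]\label{main}
For every $N\ge3$ there is $p_N>(N+2)/(N-2)$ with the following property. Let
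$(N+2)/(N-2)<p<p_N$, and let $\Omega\subset\R^N$ be any smooth bounded domain. Then
\eqref{P} has solutions in $H^1_0(\Omega)\cap L^{p+1}(\Omega)$ of each of the following two
kinds.
\begin{itemize}
\item[1)] $u$ is $C^2$ on $\overline\Omega$ except at six points of $\Omega$, and
$|x-a|^{2/(p-1)}u(x)\to c_\alpha$ as $x$ tends to any such point $a$.
\item[2)] $u$ is essentially unbounded on every non-empty open subset of $\Omega$.
\end{itemize}
In both cases $u\in L^q(\Omega)$ for all $q<N(p-1)/2$, and
$\int_\Omega|\nabla u|^2=\int_\Omega u^{p+1}$ can be taken arbitrarily small.
\end{theorem}

\begin{proof}
Fix $\eps$ so small that Theorems~\ref{proj} and \ref{reduced} apply. For $K\ge1$, let
$u^K$ be the function $u$ that corresponds to the parameters given by
Theorem~\ref{reduced}. By Theorem~\ref{linear}, $-\Delta\psi_j=V_j\psi_j+h_j$ for all $j$.
By \eqref{sum}, $-\Delta u^K=f(u^K)$ in $\mathcal D'(\Omega)$. The function $u^K$ is
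continuous on $\overline\Omega$ away from the poles, vanishes on $\Gamma$, and satisfies
$|u^K|\le C\sum_{k\le K}(\cM_k+m_k)$. By (c), it is bounded in $L^q(\Omega)$ uniformly in
$K$ for each $q<N/\alpha=N(p-1)/2$, and $\|u^K\|_{L^{p+1}}\le C(\Omega)\eta$.

Let $G$ be the Green operator of $\Omega$. The difference $u^K-Gf(u^K)$ is harmonic and
tends to zero on $\Gamma$, so it vanishes. Since $u^K\sim c_\alpha|x-a|^{-\alpha}$ at each
pole $a$, we have $f(u^K)\not\equiv0$, and therefore $u^K>0$. The functions
$w_n=G\min(f(u^K),n)$ belong to $H^1_0(\Omega)$, increase to $u^K$, and satisfy
\[
\int_\Omega|\nabla w_n|^2=\int_\Omega w_n\min(f(u^K),n)\le\int_\Omega(u^K)^{p+1}.
\]
Hence $u^K\in H^1_0(\Omega)$, and $u^K$ is a finite-energy solution. Testing the equation
with $u^K$ gives the energy identity. For $K=1$, elliptic regularity away from the poles
yields 1).

Now let $K\to\infty$. The sequence $(u^K)$ is bounded in $H^1_0$ and in $L^{q_1}$, with
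$q_1>p+1$. A subsequence thus converges weakly in $H^1_0$ and strongly in $L^{p+1}$. Its
limit $u\ge0$ solves the equation and satisfies the same $L^q$ bounds.

Fix $k$, let $j=3k$, and let $D_k'$ be the ball with centre $\xi_j$ and radius $\ell_k/8$.
It lies in the convex hull of the poles of the cluster, enlarged by $\ell_k/8$; taking
$\ell_k$ smaller in (a) if necessary, we may assume $D_k'\subset D_k$. In the units of $j$,
it is contained in $|x|\le1/2$. There $U\ge c$, the other two dipoles of the cluster are
positive, and the three corrections are $O(\kappa)$. So, for small $\eps$ and all $K\ge k$,
we have $v_k\ge c\ell_k^{-\alpha}$ on $D_k'$. The earlier clusters and the harmonic terms
are bounded by $C\Theta_k$ on $D_k'$. By (c), the later clusters have total $L^1$ norm at
most $C(\Omega)\ell_k^N$. Letting $K\to\infty$ and using (c) again, we obtain
\[
\frac1{|D_k'|}\int_{D_k'}u\ \ge\ c\ell_k^{-\alpha}-C(\Omega)\Theta_k\ \ge\
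\big(ck-C(\Omega)\big)\Theta_k\longrightarrow\infty\qquad(k\to\infty).
\]
Every non-empty open subset of $\Omega$ contains $D_k$ for infinitely many $k$, so $u$ is
essentially unbounded on it. Being superharmonic and non-trivial, $u$ is positive. This
proves 2). The energy is small because $\eta$ is arbitrary.
\end{proof}

\begin{remark}
The integrability in Theorem~\ref{main} is optimal. If $u\in H^1_0(\Omega)$ solves
$-\Delta u=gu$ with $g\in L^{N/2}$, then $u\in L^q$ for all $q<\infty$ \cite{BK}. So a
finite-energy solution of \eqref{P} in $L^{N(p-1)/2}$ is classical. Consequently, for
$p_*<p<p_N$ and $\Omega$ star-shaped, \eqref{P} has a finite-energy solution in
$L^q(\Omega)$ if and only if $q<N(p-1)/2$. In such a domain, \eqref{pid} shows that the six
residues of the solutions in 1) cannot all vanish.
\end{remark}

\begin{remark}
The solutions in 2) show that stationarity cannot be removed from the theorem of
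\cite{Pa}. By adding dummy variables, the same local conclusion holds in $\R^N$ for $p$
slightly larger than $(n+2)/(n-2)$, for each $3\le n\le N$. We do not know whether
\eqref{P} has a finite-energy solution in a ball for every $p>p_*$, nor what is the least
possible number of singular points.
\end{remark}

\medskip\noindent{\bf The whole space.}
For $p\ne p_*$, the Pohozaev identity also excludes non-trivial classical solutions of
finite energy in $\R^N$. This conclusion fails for weak solutions as well.

\begin{theorem}\label{entire}
For $(N+2)/(N-2)<p<p_N$, the equation $-\Delta u=u^p$ has a positive distributional
solution in $\R^N$ with exactly six singular points, such that $u\in L^{p+1}(\R^N)$ and
$\nabla u\in L^2(\R^N)$.
\end{theorem}

\begin{proof}
Take $K=1$ and $\ell_1=1$, and omit $H_1$ and $\cJ$. Conditions (a)--(c) were used only to
estimate $\cJ$, so Theorems~\ref{proj} and \ref{reduced} still hold. They give a solution
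$u=v_1$ of $-\Delta u=f(u)$ in $\mathcal D'(\R^N)$, with $|u|\le C\cM_1$ and
$u\sim c_\alpha|x-a|^{-\alpha}$ at the six poles. We have $u\in L^{p+1}(\R^N)$ because
$\alpha(p+1)<N<\tau(p+1)$. Since $\tau p>2$, the Newtonian potential of $f(u)$ is well
defined and tends to zero at infinity. So it coincides with $u$, and $u>0$. Replacing
$f(u)$ by $1_{\{|x|<n\}}\min(f(u),n)$ and arguing as in the proof of Theorem~\ref{main}, we
get $\int|\nabla u|^2\le\int u^{p+1}$.
\end{proof}

\end{document}
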